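\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Continuity and smoothness of the density of states]
{Continuity and smoothness of the density of states of the Anderson model
in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\begin{abstract}
We prove that the density of states of the Anderson model on $\mathbb{Z}^d$
is continuous at every energy, for every $d$ and every strength of disorder,
if the single-site law has a density of bounded variation and a finite moment
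of some positive order. The uniform distribution is included.
The modulus of continuity is at most $C\exp(-c(\log 1/h)^{1/d})$.

Our second main result is that for Gaussian potentials the density of states
is infinitely differentiable, again in all dimensions and at any disorder.

No localization is used. Both proofs rest on introducing absorption into the
model in a way that leaves the averaged Green function almost unchanged.
\end{abstract}

\section{Introduction}

The subject of this paper is the regularity of the averaged spectral measure $\nu$
of the Anderson operator
$$
(Hf)(x)=J\sum_{y\sim x}f(y)+\omega_xf(x),\qquad x\in\mathbb{Z}^d,
$$
where $J>0$ and the $\omega_x$ are independent random variables with a common
density~$\rho$. Wegner \cite{W} showed that if $\rho$ is bounded, then $\nu$ has a
bounded density~$n$, called the density of states. This function is expected to be
regular at all energies, and in particular to have no singularity at a mobility
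edge. For $d\ge2$ it has been an open problem whether $n$ is even continuous.
Background on the regularity problem can be found in \cite{KM} and~\cite{DKM}.

Our first main result (Section~4) solves this problem. If $\rho$ has bounded
variation and a finite moment of some positive order, then for all $d$ and $J$
the function $n$ is continuous on the whole line, and on bounded intervals
$$
|n(E)-n(E')|\le C\exp\Bigl(-c\Bigl(\log\frac1{|E-E'|}\Bigr)^{1/d}\Bigr).
$$
Thus the integrated density of states is continuously differentiable.
Our second main result (Section~5) is that
$$
n\in C^\infty(\mathbb{R})\quad\hbox{if $\rho$ is Gaussian,}
$$
also for all $d$ and~$J$.

Let us compare this with earlier work. For $d=1$, smoothness was proved by
Simon and Taylor \cite{ST} and by Campanino and Klein \cite{CK}. On the Bethe
lattice, analyticity for laws close to the Cauchy law is due to Acosta and
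Klein \cite{AK}. On $\mathbb{Z}^d$ with $d\ge2$, the Cauchy law gives the exactly
solvable model of Lloyd \cite{L}. Constantinescu, Fr\"ohlich and Spencer
\cite{CFS} obtained analyticity at high disorder or large energy for analytic
densities, including the Gaussian one. Bovier, Campanino, Klein and Perez
\cite{BCKP} proved smoothness at high disorder for wider classes of laws.
The closest general result known to us is that of Dolai, Krishna and Mallick
\cite{DKM}, who proved differentiability of $n$ for sufficiently smooth $\rho$
in the region where fractional moments of the Green function decay exponentially.
A condition of this kind cannot cover the whole model: according to the recent
preprint \cite{OAI}, for $d\ge3$ and weak uniform disorder there is an interval of
absolutely continuous spectrum. To our knowledge, Wegner's bound was the best
regularity result valid at all energies and all disorders for the uniform and
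Gaussian laws in dimensions $d\ge2$.

Our argument resembles the scheme by which Bogachev, Kosov and Zelenov \cite{BKZ} proved
fractional smoothness of distributions of Gaussian polynomials. They insert a
regularizing factor depending on a small parameter, bound the derivative of the
regularized part by a negative power of this parameter, show that the remainder
is small, and balance the two bounds. Their fractional Hardy--Landau--Littlewood
inequality comes from a similar splitting into a smoothed part and a remainder.
We split the Stieltjes transform $m$ of~$\nu$, writing
$$
m=F_p+(m-F_p),
$$
where $F_p$ is the averaged Green function of a model in which the site $x$ is made
absorbing with probability~$pa_x$. Absorption suppresses long paths, which gives
a bound on~$F_p'$. To handle jumps of $\rho$ we also use, as in
\cite[Section~3]{BKZ}, the $L^1$ estimate for the difference between a density of
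Nikol'skii--Besov class and its mollification.

The new ingredient is the reason why the remainder is small. In \cite{BKZ} the
regularizing factor is close to $1$ with high probability. Here it may destroy a
large part of the wave function. We choose $a_x$ to be the relative density of the
law of the potential near $x$ after averaging along a monotone flow. A wave that
reaches $x$ from far away acquires a rapidly rotating phase along this flow, so its
contribution to $m-F_p$ cancels. For Gaussian potentials there is a more precise
construction. We find another single-site law whose averaged Green function at
$z+is$ agrees with $m(z)$ up to an error $O(s^A/\im z)$ for every~$A$.

Several classical devices enter the proofs: the equivalence of a Cauchy variable
with an imaginary potential \cite{L}, complex translation of the potential
\cite{CFS}, spectral averaging \cite{W}, and the exponential weights of Combes and
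Thomas \cite{CT}. Replacing a random potential by an absorbing one with the same
averaged scattering is also the idea of the coherent potential
approximation~\cite{Sov}.

\section{Definitions and notation}

We write $z=E+i\eta$ with $\eta>0$ and put
$$
\nu(\,\cdot\,)=\E\langle\delta_0,1_{(\cdot)}(H)\delta_0\rangle,\qquad
m(z)=\int\frac{\nu(dt)}{t-z},\qquad
Sf(z)=\int\frac{f(t)\,dt}{t-z}.
$$
All computations take place on the torus $\T=(\mathbb{Z}/L\mathbb{Z})^d$ with
adjacency matrix~$A$. Set
$$
m_L(z)=|\T|^{-1}\,\E\tr(JA+\omega-z)^{-1}.
$$
It is standard that $m_L(z)\to m(z)$ as $L\to\infty$ (see \cite[Chapter~3]{AW}).
Since $|m_L|\le1/\eta$, all derivatives converge as well. Hence it suffices to prove
bounds at a fixed $z$ that are uniform in large~$L$. By $B_r$ we denote the cube
$\{x\colon |x|_\infty\le r\}$.

A complex potential $w=(w_x)_{x\in\T}$ is called admissible if $h_x:=-\im w_x\ge0$
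for all~$x$. We call $h$ the absorption. The Green function
$$
G=(JA+w-z)^{-1}
$$
is then a symmetric matrix, holomorphic in $w$ and~$z$, and it satisfies the Ward
identity
\begin{equation}\label{ward}
\im\langle f,Gf\rangle=\sum_y(\eta+h_y)|(Gf)(y)|^2 .
\end{equation}

Let $G^\circ$ be the Green function of $\T\setminus\{0\}$, extended by zero. Put
$$
v=J\sum_{y\sim0}\delta_y,\qquad u=\delta_0-G^\circ v,\qquad
\zeta=z+\langle v,G^\circ v\rangle,\qquad q=\sum_yu(y)^2 .
$$
None of these depends on~$w_0$. We have
\begin{equation}\label{equ}
(JA+w-z)u=(w_0-\zeta)\delta_0,
\end{equation}
and the Schur complement formula reads
$G(x,y)=G^\circ(x,y)+u(x)u(y)/(w_0-\zeta)$. In particular,
\begin{equation}\label{schur}
G(y,0)=\frac{u(y)}{w_0-\zeta},\quad
G^2(0,0)=\frac{q}{(w_0-\zeta)^2},\quad
\tr G=\tr G^\circ+\frac{q}{w_0-\zeta}.
\end{equation}
Pairing (\ref{equ}) with $u$ gives
\begin{equation}\label{defW}
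W:=\im(\zeta-w_0)=\sum_y(\eta+h_y)|u(y)|^2 .
\end{equation}
Taking $w_0$ real here, we get
\begin{equation}\label{qb}
\eta|q|\le\eta\|u\|^2\le\im\zeta .
\end{equation}
Finally, the first formula in (\ref{schur}), applied at any site $y$, yields the
spectral averaging bound. If $t=\re w_y$ varies and all other data are fixed, then
\begin{equation}\label{weg}
\int g(t)\im G(y,y)\,dt\le\pi\|g\|_\infty\quad\hbox{for every bounded } g\ge0 .
\end{equation}

The letters $C,c$ denote positive constants that may change from line to line.
They may depend on $d$, $J$, $\rho$ and the bounded range of energies under
consideration, but not on $L$, $\eta$ or the auxiliary parameters.

\section{Estimates for Green functions with absorption}

We begin with a criterion for continuity, which goes back to Hardy and Littlewood.

\begin{proposition}\label{crit}
Let $f$ be holomorphic in the upper half-plane and let $I$ be a compact interval.
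Suppose that
$$
|f'(E+i\eta)|\le\Omega(\eta)/\eta,\qquad E\in I,\ 0<\eta\le\eta_1,
$$
where $\int_0^{\eta_1}\Omega(\eta)\,d\eta/\eta<\infty$. Then $f(E+i\eta)$ converges
uniformly on $I$ as $\eta\to0$. For $E,E'\in I$ with $0<h=|E-E'|\le\eta_1$ one has
$$
|f(E+i0)-f(E'+i0)|\le\Omega(h)+2\int_0^h\Omega(\eta)\,\frac{d\eta}{\eta}.
$$
If $f=m$, then $\nu$ has density $\pi^{-1}\im m(E+i0)$ in the interior of~$I$.
\end{proposition}
\begin{proof}
Integrating $f'$ along vertical segments gives the uniform convergence.
Integrating along the broken line $E$, $E+ih$, $E'+ih$, $E'$ gives the estimate.
The last assertion is the Stieltjes inversion formula.
\end{proof}

The next lemma is a Combes--Thomas estimate that allows some sites to have very
little absorption. Fix $h_*>0$ and call an edge \emph{absorbing} if $h\ge h_*$ at
both of its ends. Let
$$
\beta=\log\bigl(1+h_*/(Jd)\bigr).
$$

\begin{lemma}\label{escape}
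Let $w$ be admissible and $L>10r$. Suppose that

{\rm(a)} every self-avoiding path of $r$ edges starting at $0$ contains at least
$r/2$ absorbing edges;

{\rm(b)} $h_y\ge\eta^{1/2}$ for all $y\in B_r$.

\noindent
Then $\eta\|u\|^2\le(e^{-\beta r/2}+\eta^{1/2})W$.
\end{lemma}
\begin{proof}
Let $D(y)$ be the least number of absorbing edges on a path from $0$ to~$y$, and
let $f=e^{\beta D}$. Multiply (\ref{equ}) by $f\bar u$, sum over $\T$ and take
imaginary parts. Since $f(0)=u(0)=1$, we get
$$
\sum_y(\eta+h_y)f(y)|u(y)|^2
=W+J\sum_{\{y,y'\}}\bigl(f(y)-f(y')\bigr)\im\bigl(\overline{u(y)}u(y')\bigr),
$$
where the last sum is over edges. Only absorbing edges contribute to it, and on
such an edge $|f(y)-f(y')|\le(e^\beta-1)\min(f(y),f(y'))$. Each site belongs to
$2d$ edges, so the last term is at most
$$
Jd(e^\beta-1)\sum_{y\colon h_y\ge h_*}f(y)|u(y)|^2\le\sum_yh_yf(y)|u(y)|^2 .
$$
Hence $\eta\sum_yf(y)|u(y)|^2\le W$. By (a) we have $D\ge r/2$ outside $B_r$, so
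$$
\eta\sum_{y\notin B_r}|u(y)|^2\le e^{-\beta r/2}W .
$$
By (b) and (\ref{defW}), $\eta\sum_{y\in B_r}|u(y)|^2\le\eta^{1/2}W$.
\end{proof}

We also need an elementary form of unique continuation. Fix a neighbor $e$ of $0$
and let $Y$ consist of $e$ and all its neighbors other than~$0$.

\begin{lemma}\label{uc}
Let $w$ be admissible, let $z$ range over a bounded set, and suppose that $w_e$
is real and $|w_e|\le R$, where $R\ge1$. Then
$$
\im G(0,0)\le CR^2\Bigl(1+\sum_{y\in Y}\im G(y,y)\Bigr).
$$
The constant does not depend on the other values of~$w$.
\end{lemma}
\begin{proof}
By (\ref{ward}), $\|f\|_*=(\im\langle f,Gf\rangle)^{1/2}$ is a norm. The vector
$f_e=(JA+w-z)\delta_e$ satisfies $Gf_e=\delta_e$, so $\|f_e\|_*^2=\eta$. Now apply
the triangle inequality to the identity
$$
J\delta_0=f_e-(w_e-z)\delta_e-J\sum_{y\sim e,\ y\ne0}\delta_y .\qedhere
$$
\end{proof}

\section{Continuity of the density of states}

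\begin{theorem}\label{main}
Let $d\ge1$ and $J>0$. Suppose that the density $\rho$ has bounded variation and
$\int|t|^\kappa\rho(t)\,dt<\infty$ for some $\kappa>0$. Then $\nu$ has a continuous
density~$n$. Moreover, for every $E_0>0$ there are $C,c>0$ such that
$$
|n(E)-n(E')|\le C\exp\Bigl(-c\Bigl(\log\frac1{|E-E'|}\Bigr)^{1/d}\Bigr)
$$
whenever $|E|,|E'|\le E_0$ and $0<|E-E'|<1/2$.
\end{theorem}

We first construct the regularized model and then prove two lemmas about it.

We represent $\rho$ as a mixture of uniform densities. Take its lower
semicontinuous version, choose a point $(t,\lambda)$ uniformly under its graph,
and let $(c-l,c+l)$ be the component of $\{\rho>\lambda\}$ containing~$t$.
Given this component, $t$ is uniformly distributed in it. So we may assume that
$$
\omega_y=c_y+l_y\xi_y,
$$
where the triples $(c_y,l_y,\xi_y)$ are independent and identically distributed,
and $\xi_y$ is uniform on $[-1,1]$ and independent of $(c_y,l_y)$.
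The integral over $\lambda$ of the number of components of $\{\rho>\lambda\}$ is at
most the variation of~$\rho$. Hence $\Prob(l_y<\varepsilon)\le C\varepsilon$, and the
variable $\tau_y=l_y(1-\xi_y^2)$ satisfies
\begin{equation}\label{tau}
\Prob(\tau_y<\varepsilon^2)\le C\varepsilon .
\end{equation}
Fix $h_*>0$ so small that
\begin{equation}\label{hstar}
4d\,\Prob(\tau_y<16h_*)^{1/4}\le e^{-1}.
\end{equation}
Let $\beta$ be as in Section~3 and put $c_1=\min(1,\beta/2)$.

Let $r$ be a sufficiently large integer, let $L>10r$, and set
$$
B=B_r,\qquad B'=B_{2r},\qquad V=|B|=(2r+1)^d,\qquad M=3^V .
$$
Until the end of the proof of Lemma~\ref{deriv} we assume that
\begin{equation}\label{range}
|z|\le E_0+1,\qquad 0<\eta\le M^{-8},\qquad 0\le p\le M^{-6}.
\end{equation}

We use the M\"obius flow
$$
\varphi_t(\xi)=\frac{\xi+t}{1+t\xi},\qquad \xi\in[-1,1],\quad |t|<1 .
$$
For complex $t$ one has
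\begin{equation}\label{imflow}
\im\varphi_t(\xi)=\frac{(1-\xi^2)\im t}{|1+t\xi|^2}.
\end{equation}
For real $t\in[-1/2,1/2]$ it maps the uniform law on $[-1,1]$ to the law with
relative density
$$
j_t(\xi)=\frac{1-t^2}{(1-t\xi)^2},\qquad 1-2|t|\le j_t\le3 .
$$
Define
\begin{equation}\label{defa}
a_x=\int_{-1/2}^{1/2}e^{-8c_1rt^2}\prod_{y\in x+B}j_t(\xi_y)\,dt .
\end{equation}
For $|t|\le1/(4V)$ both the exponential and the product are at least~$1/2$.
Therefore
\begin{equation}\label{abound}
1/(8V)\le a_x\le M .
\end{equation}

Given all the triples $(c_y,l_y,\xi_y)$, let $\sigma_x\in\{0,1\}$ be independent
marks that equal $1$ with probability~$pa_x$. The regularized model has the
admissible potential $w=\omega-i\sigma$. Its law is translation invariant. Put
$$
F_p(z)=|\T|^{-1}\E\tr G=\E G(0,0).
$$
Note that $F_0=m_L$.

The marks near the origin depend on the potential in~$B$, but this dependence is
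weak. For $U\subset B'$ let $\E_U$ denote the expectation after the marks in $B'$
have been replaced by the indicator of~$U$. The probabilities of the marks outside
$B'$ do not involve sites of~$B$. Hence under $\E_U$ the triples at the sites of
$B$ are independent of each other, of all other triples, and of all marks.
Given the triples and the outer marks, the marks in $B'$ equal $1_U$ with
probability at most $(pM)^{|U|}$. They fail to vanish identically with probability
at most
$$
\vartheta:=|B'|\,pM\le M^{-2}.
$$
Since $\sum_{U\ne\emptyset}(pM)^{|U|}\le e^\vartheta-1\le2\vartheta$, it follows that
\begin{equation}\label{dec}
|\E f-\E_\emptyset f|\le3\vartheta\max_U\E_U|f|,
\qquad\hbox{and}\qquad
\E_\emptyset f\le2\E f\ \hbox{ if }f\ge0 .
\end{equation}
By (\ref{weg}) and (\ref{dec}),
\begin{equation}\label{weg2}
\E_U\im G(0,0)\le\pi\|\rho\|_\infty,\qquad \E\im G(0,0)\le C .
\end{equation}

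The first lemma estimates the remainder. The exponentially small factor in it is
the purpose of the choice~(\ref{defa}).

\begin{lemma}\label{rem}
Under the conditions {\rm(\ref{range})} one has
$$
|F_p(z)-m_L(z)|\le C\,\frac p\eta\,e^{-c_1r/2}.
$$
\end{lemma}
\begin{proof}
Differentiating the product law of the marks, we find
$$
\partial_pF_p=|\T|^{-1}\sum_x
\E\bigl[a_x\bigl(\tr G|_{\sigma_x=1}-\tr G|_{\sigma_x=0}\bigr)\bigr].
$$
By translation invariance and (\ref{schur}), this equals $\E[a_0\Psi]$, where
$$
\Psi=\frac{iq}{(\omega_0-i-\zeta)(\omega_0-\zeta)} .
$$
We regard $\Psi$ as a holomorphic function of the variables $\omega_y$, $y\in B$,
in the closed lower half-plane. Let $W$ be given by (\ref{defW}) with
$w_0=\omega_0$. Since $|\omega_0-i-\zeta|\ge1$ and $|\omega_0-\zeta|\ge W$, we have
\begin{equation}\label{psi}
|\Psi|\le\|u\|^2/W\le1/\eta .
\end{equation}
Hence, by (\ref{abound}) and (\ref{dec}),
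\begin{equation}\label{step1}
|\partial_pF_p-\E_\emptyset[a_0\Psi]|\le3\vartheta M/\eta\le3e^{-r}/\eta .
\end{equation}

Let $\Psi_t$ be the value of $\Psi$ after replacing $\omega_y$ by
$c_y+l_y\varphi_t(\xi_y)$ for all $y\in B$. The definition of $a_0$ and a change of
variables in the $\xi_y$ give
$$
\E_\emptyset[a_0\Psi]=\E_\emptyset\int_{-1/2}^{1/2}e^{-8c_1rt^2}\Psi_t\,dt .
$$
By (\ref{imflow}), the new potential is admissible if $\im t\le0$ and $|t|<1$.
For such $t$ the function $\Psi_t$ is holomorphic in $t$ and obeys~(\ref{psi}).
We replace the segment of integration by the other three sides of the rectangle
$$
|\re t|\le1/2,\qquad -1/4\le\im t\le0 .
$$
On the vertical sides $|e^{-8c_1rt^2}|\le e^{-3c_1r/2}$, so they contribute at most
$e^{-3c_1r/2}/\eta$.

On the bottom side, (\ref{imflow}) shows that $h_y\ge\tau_y/16$ for $y\in B$.
We check that Lemma~\ref{escape} applies with high probability. If its
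condition (a) fails, then some self-avoiding path of $r$ edges from $0$ has more
than $r/4$ vertices with $\tau_y<16h_*$. All vertices of such a path lie in~$B$.
There are at most $(2d)^r$ paths, and each has $2^{r+1}$ subsets of vertices.
By (\ref{hstar}), the probability that (a) fails is therefore at most~$2e^{-r}$.
By (\ref{tau}), condition (b) fails with probability at most
$CV\eta^{1/4}\le Ce^{-r}$. Using Lemma~\ref{escape} when both conditions hold, and
(\ref{psi}) otherwise, we obtain
$$
\E_\emptyset|\Psi_t|\le Ce^{-c_1r}/\eta\qquad\hbox{on the bottom side.}
$$
On that side $|e^{-8c_1rt^2}|\le e^{c_1r/2}$. Thus
$|\E_\emptyset[a_0\Psi]|\le Ce^{-c_1r/2}/\eta$. It remains to combine this with
(\ref{step1}) and integrate in~$p$.
\end{proof}

The second lemma estimates the derivative in $z$ of the regularized part.
Put $\alpha=\min(1/4,\kappa/8)$.

\begin{lemma}\label{deriv}
Under the conditions {\rm(\ref{range})}, for $p>0$ and $\varepsilon\in(0,1)$ one has
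$$
\eta|F_p'(z)|\le C\Bigl(e^{-r}+\frac{V\eta}{p\,\varepsilon^2}+\varepsilon^\alpha\Bigr).
$$
\end{lemma}
\begin{proof}
We have $F_p'=\E G^2(0,0)$, and $\eta|G^2(0,0)|\le\im G(0,0)$ by (\ref{ward}).
By (\ref{dec}) and (\ref{weg2}), replacing $\E$ by $\E_\emptyset$ changes
$\eta F_p'$ by at most $C\vartheta\le Ce^{-r}$. Let $\rho_\varepsilon$ be the
convolution of $\rho$ with the Cauchy density
$\varepsilon/(\pi(t^2+\varepsilon^2))$. Under $\E_\emptyset$ the variable $\omega_0$
is independent of $(q,\zeta)$. So (\ref{schur}) gives
$\eta\E_\emptyset G^2(0,0)=I_1+I_2$, where
$$
I_1=\E_\emptyset\int\frac{\eta q\,\rho_\varepsilon(t)}{(t-\zeta)^2}\,dt,\qquad
I_2=\E_\emptyset\int\frac{\eta q\,(\rho-\rho_\varepsilon)(t)}{(t-\zeta)^2}\,dt .
$$

We first estimate $I_1$. The function $t\mapsto(t-\zeta)^{-2}$ is bounded and
holomorphic in the lower half-plane. By the Poisson formula,
$$
I_1=\E_\emptyset\frac{\eta q}{(\omega_0-i\varepsilon-\zeta)^2}.
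$$
Since $|\omega_0-i\varepsilon-\zeta|\ge\varepsilon|\omega_0-i-\zeta|$, we get
$$
|I_1|\le\varepsilon^{-2}\E_\emptyset X\le2\varepsilon^{-2}\E X,\qquad
X=\frac{\eta\|u\|^2}{|\omega_0-i-\zeta|^2}.
$$
The variable $X$ is not a function of $\sigma_0$, and on the event $\sigma_0=1$ it
equals $\eta\sum_y|G(y,0)|^2$. Using in turn (\ref{abound}), translation invariance
with the symmetry of~$G$, and then (\ref{ward}) and (\ref{weg2}), we obtain
\begin{align*}
\frac p{8V}\,\E X&\le\E[\sigma_0X]
=\eta\,\E\sum_y\sigma_0|G(y,0)|^2\\
&=\eta\,\E\sum_x\sigma_x|G(x,0)|^2
\le\eta\,\E\im G(0,0)\le C\eta .
\end{align*}
Hence $|I_1|\le CV\eta/(p\varepsilon^2)$.

To estimate $I_2$, let $G_t$ be the Green function with $\omega_0$ set equal to~$t$.
By (\ref{qb}), $\eta|q|\,|t-\zeta|^{-2}\le\im G_t(0,0)$, so
$$
|I_2|\le\E_\emptyset\int|\rho-\rho_\varepsilon|(t)\im G_t(0,0)\,dt .
$$
Let $R\ge1$ and let $e$, $Y$ be as in Lemma~\ref{uc}. By (\ref{weg}), the event
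$|\omega_e|>R$ contributes at most
$\pi\|\rho\|_\infty\Prob(|\omega_e|>R)\le CR^{-\kappa}$.
On its complement we apply Lemma~\ref{uc} to~$G_t$. For each fixed $t$ and each
$y\in Y$, averaging over $\omega_y$ gives
$\E_\emptyset\im G_t(y,y)\le\pi\|\rho\|_\infty$. Therefore
$$
|I_2|\le CR^{-\kappa}+CR^2\|\rho-\rho_\varepsilon\|_{L^1}.
$$
As $\rho$ has bounded variation,
$\|\rho(\cdot+s)-\rho\|_{L^1}\le C\min(1,|s|)\le C|s|^{1/2}$. Integrating this
against the Cauchy density yields
$\|\rho-\rho_\varepsilon\|_{L^1}\le C\varepsilon^{1/2}$.
The choice $R=\varepsilon^{-1/8}$ gives $|I_2|\le C\varepsilon^\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $z_0=E+i\eta_0$, where $|E|\le E_0$ and $\eta_0$ is small. Let $r$ be the largest
integer for which $2\eta_0\le M^{-8}$. Then $r\ge c(\log1/\eta_0)^{1/d}$. Take
$$
K=e^{c_1r/4},\qquad p=K\eta_0,\qquad \varepsilon=K^{-1/3}.
$$
The conditions (\ref{range}) hold throughout the disc $|z-z_0|\le\eta_0/2$.
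By Lemma~\ref{rem}, we have $|F_p-m_L|\le C/K$ in this disc. The Cauchy estimate
gives $\eta_0|F_p'(z_0)-m_L'(z_0)|\le C/K$. Adding the bound of
Lemma~\ref{deriv}, we find
$$
\eta_0|m_L'(z_0)|\le C\bigl(K^{-1}+e^{-r}+VK^{-1/3}+K^{-\alpha/3}\bigr)\le Ce^{-cr}.
$$
Letting $L\to\infty$, we arrive at
$$
|m'(E+i\eta)|\le\Omega(\eta)/\eta,\qquad
\Omega(\eta)=C\exp\bigl(-c(\log1/\eta)^{1/d}\bigr),
$$
for $|E|\le E_0$ and all small~$\eta$. The integral
$\int_0^h\Omega(\eta)\,d\eta/\eta$ converges and is bounded by an expression of the
same form as $\Omega(h)$, with other constants. Since $E_0$ is arbitrary,
Proposition~\ref{crit} completes the proof.
\end{proof}

\begin{remark}
The hopping term is essential: for $J=0$ one has $n=\rho$, which may have jumps.
Lemma~\ref{uc} is the step that removes them. For $d\ge2$ our modulus of continuity
is weaker than every power of $|E-E'|$. This is because the phase cancellation gains
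a factor exponential in the radius of~$B$, while the upper bound on $a_x$ is
exponential in its volume. We do not prove H\"older continuity of $n$ for the
uniform law in these dimensions.
\end{remark}

\section{The Gaussian case}

For Gaussian potentials the absorption can be taken constant, and it can be
compensated by changing the law of one site at a time. After an affine change of
the energy, which alters only the value of~$J$, we may assume that $\rho$ equals
$$
\gamma(t)=\pi^{-1/2}e^{-t^2}.
$$
Ideally we would find a probability density whose Stieltjes transform at
$\zeta+is$ equals $S\gamma(\zeta)$. The exact solution of this equation has negative
tails. The next lemma shows that on bounded sets of $\zeta$ there is a nonnegative
solution with a very small error.

\begin{lemma}\label{dens}
There are absolute constants $c_0,C>0$ with the following property. For every
sufficiently small $s>0$ there is an entire function $\rho_s$ which is a probability
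density on~$\mathbb{R}$, satisfies
$$
|\rho_s(t)|\le4\gamma(\re t)\qquad\hbox{for }-1\le\im t\le0,
$$
and, with $N=\lfloor c_0\log(1/s)\rfloor$, satisfies
$$
|S\rho_s(\zeta+is)-S\gamma(\zeta)|\le\Bigl(\frac{C(1+|\zeta|)}{\sqrt N}\Bigr)^N
\qquad\hbox{for }\im\zeta>0 .
$$
\end{lemma}
\begin{proof}
All constants in this proof are absolute. Let
$$
\theta^*(t)=\frac1{2\pi}\int(e^{s|k|}-1)e^{-k^2/4}e^{ikt}\,dk .
$$
This function is entire, real on $\mathbb{R}$, and has integral zero. The formula
$Sf(\zeta)=i\int_0^\infty e^{ik\zeta}\hat f(k)\,dk$, together with
$\hat\gamma(k)=e^{-k^2/4}$, shows that
\begin{equation}\label{exact}
S(\gamma+\theta^*)(\zeta+is)=S\gamma(\zeta).
\end{equation}
The Fourier transform of $\theta^*$ has $L^1$-norm $O(s)$, and its second derivative
is a measure of total variation~$O(s)$. This, and a direct estimate of the integral
for complex~$t$, give
$$
|\theta^*(t)|\le\frac{Cs}{1+t^2}\ \ (t\in\mathbb{R}),\qquad
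|\theta^*(t)|\le Cs\,e^{2|t|^2}\ \ (t\in\mathbb{C}).
$$

Let $N\ge2$ be an integer and put
$$
b=\sqrt N,\qquad \langle t\rangle=1+|t|/b,\qquad g(t)=e^{-2t^2}.
$$
For real $t$ and $0\le j\le4N$ we have
\begin{equation}\label{br}
\langle t\rangle^je^{-t^2}\le e^{j|t|/b-t^2}\le C^N .
\end{equation}
Let $P$ be the Taylor polynomial of degree $N-1$ of $\theta^*/g$ at zero.
On the disc $|t|\le2b$ we have $|\theta^*/g|\le sC^N$. By the Cauchy estimates,
$$
|P(t)|\le sC^N\langle t\rangle^N\ \ (t\in\mathbb{C}),\qquad
|(\theta^*/g-P)(t)|\le sC^N(|t|/b)^N\ \ (|t|\le b).
$$
Treating $|t|\le b$ and $|t|>b$ separately and using (\ref{br}), we conclude that
the function $f=(t/b)^{-N}(\theta^*-Pg)$ satisfies
$$
|f(t)|\le sC^N\langle t\rangle^{-N-2},\qquad t\in\mathbb{R}.
$$

Let $p_0,\dots,p_N$ be the real orthonormal polynomials for the weight~$g$.
Since $\int_{-b}^bp_j^2\,dt\le e^{2N}$, expansion in Legendre polynomials on
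$[-b,b]$ gives $|p_j(t)|\le C^N\langle t\rangle^N$ for all complex~$t$. Define
$$
Q=\sum_{j=0}^Np_j\int p_jf\,dt .
$$
Then $|Q(t)|\le sC^N\langle t\rangle^N$ and $\|Qg-f\|_{L^1}\le sC^N$. Moreover,
$Qg-f$ is orthogonal in $L^2(dt)$ to all polynomials of degree at most~$N$, the
integrals being absolutely convergent. Now put
$$
\theta=\bigl(P+(t/b)^NQ\bigr)g,\qquad \rho_s=\gamma+\theta .
$$
By construction,
$$
\theta-\theta^*=(t/b)^N(Qg-f).
$$
It follows that $\int\theta\,dt=0$. Also, $(t^N-\zeta^N)/(t-\zeta)$ is a polynomial
in $t$ of degree $N-1$, so
$$
S(\theta-\theta^*)(\zeta)=(\zeta/b)^N\,S(Qg-f)(\zeta).
$$
At the point $\zeta+is$ the last factor is at most $\|Qg-f\|_{L^1}/s\le C^N$.
Together with (\ref{exact}) this gives the required error bound.

Finally, $|\theta(t)|\le sC^N\langle t\rangle^{2N}|g(t)|$. By (\ref{br}), in the strip
$-1\le\im t\le0$ we have $|\theta(t)|\le sC_1^N\gamma(\re t)$ with an absolute
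constant $C_1>1$. Take $c_0=1/\log C_1$, so that $sC_1^N\le1$. Then $\rho_s\ge0$
on~$\mathbb{R}$. In the strip $|\gamma(t)|\le e\,\gamma(\re t)$, whence
$|\rho_s(t)|\le4\gamma(\re t)$.
\end{proof}

Let $m_{L,s}$ denote the function $m_L$ of the Anderson model with the same $J$ and
single-site density~$\rho_s$.

\begin{proposition}\label{shift}
For all $A,E_0>0$ there is a number $C$ such that, for all $L\ge3$, all sufficiently
small $s$, and all $z$ in the upper half-plane with $|z|\le E_0$,
$$
|m_L(z)-m_{L,s}(z+is)|\le Cs^A/\eta .
$$
\end{proposition}
\begin{proof}
Let $p\in[0,1]$. Choose the potential independently at each site as follows.
With probability $1-p$ put $w_x=\omega_x$, where $\omega_x$ has density~$\gamma$.
With probability $p$ put $w_x=\omega_x-is$, where $\omega_x$ has density~$\rho_s$.
The function $F(p)=|\T|^{-1}\E\tr G$ equals $m_L(z)$ at $p=0$ and $m_{L,s}(z+is)$
at $p=1$. By translation invariance and (\ref{schur}),
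$$
F'(p)=\E\bigl[q\,\Delta(\zeta)\bigr],\qquad
\Delta(\zeta)=S\rho_s(\zeta+is)-S\gamma(\zeta).
$$
We have $|\Delta(\zeta)|\le2/\im\zeta$. So by (\ref{qb}) the quantity
$q\Delta(\zeta)$ is bounded by $2/\eta$ for all admissible~$w$. It is also
holomorphic in~$w$.

For each of the $2d$ neighbors $y$ of the origin, we move the integral over
$\omega_y$ to the line $\im\omega_y=-1$. This is legitimate, since both densities
are entire and bounded by $4\gamma(\re t)$ in the strip. The resulting complex
measure has total variation at most~$4^{2d}$. On the new contours $h_y\ge1$ for all
$y\sim0$. Hence (\ref{defW}) gives
$$
\sum_{y\sim0}|u(y)|^2\le\im(\zeta-z)\le|\zeta-z| .
$$
On the other hand, $\zeta-z=-J\sum_{y\sim0}u(y)$, so
$$
|\zeta-z|^2\le2dJ^2\sum_{y\sim0}|u(y)|^2 .
$$
Thus $|\zeta|\le R:=E_0+2dJ^2$, and $|q|\le R/\eta$ by (\ref{qb}).
Lemma~\ref{dens} now yields
$$
|F'(p)|\le4^{2d}\,\frac R\eta\Bigl(\frac{C(1+R)}{\sqrt N}\Bigr)^N .
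$$
Since $N=\lfloor c_0\log(1/s)\rfloor$, the last factor is $O(s^A)$ for every~$A$.
Integration over $p$ completes the proof.
\end{proof}

\begin{theorem}\label{gauss}
Let $d\ge1$, $J>0$, and let the $\omega_x$ be independent Gaussian variables with
the same mean and the same positive variance. Then the density of states belongs
to~$C^\infty(\mathbb{R})$.
\end{theorem}
\begin{proof}
Fix an integer $k\ge1$. Let $z=E+i\eta$, where $E$ lies in a bounded interval and
$\eta$ is small. Since $m_{L,s}$ is the Stieltjes transform of a probability measure,
$$
|m_{L,s}^{(k)}(z+is)|\le k!\,s^{-k-1}.
$$
Apply Proposition~\ref{shift} and the Cauchy estimate on the disc of radius
$\eta/2$ about~$z$. This gives
$$
|m_L^{(k)}(z)|\le k!\,s^{-k-1}+Cs^A\eta^{-k-1},
$$
where $C$ may depend on $k$ and~$A$. Choose $s=\eta^{1/(2k+2)}$ and $A=2(k+1)^2$,
and let $L\to\infty$. We obtain
$$
|m^{(k)}(E+i\eta)|\le C\eta^{-1/2}.
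$$
By Proposition~\ref{crit}, the functions $m^{(k-1)}(E+i\eta)$ converge locally
uniformly in $E$ as $\eta\to0$. This holds for every~$k$. Therefore
$n(E)=\pi^{-1}\im m(E+i0)$ has continuous derivatives of all orders.
\end{proof}

\begin{remark}
Theorems \ref{main} and \ref{gauss} concern the averaged spectral measure, and they
give no information on the spectral type of~$H$. They show that a transition
between localized and extended states, wherever it occurs, produces no
discontinuity of the density of states. In the Gaussian case it produces no
discontinuity of any derivative. We do not know whether in that case $n$ is real
analytic for all $d$ and~$J$.
\end{remark}

\end{document}
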